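\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\AP}{{\mathrm{AP}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{quest}{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Typical Almost Periodic Spectra]{The Spectrum of Almost Every Multidimensional Almost Periodic Schr\"odinger Operator Contains a Half-Line and Has No Cantor Part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectrum of a typical almost periodic Schr\"odinger operator in dimension $d\ge2$ has been expected to contain a half-line and to be a Cantor set at low energies. Taking ``typical'' to mean almost every, in the sense of prevalence, we prove the first statement and disprove the second. For almost every almost periodic potential, the density of states measure has a $C^\infty$ density, and this density is asymptotic to the free one at high energies. The same holds over every non-periodic ergodic system, including tiling spaces. A version for quasi-periodic potentials of finite smoothness holds without any arithmetic condition on the frequencies. The proof combines a sum rule for arbitrary bounded potentials, which yields an abstract Bethe--Sommerfeld criterion, with a second moment estimate for the heat kernel at complex times.
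\end{abstract}

\maketitle

\section{Introduction}

One of the first questions about a Schr\"odinger operator
\[
H_V=-\Delta+V\quad\text{in }L^2(\R^d)
\]
concerns the shape of its spectrum $\sigma(H_V)$: where are the gaps, and do they stop? For periodic $V$, the answer depends on the dimension. If $d=1$, there are generically infinitely many gaps \cite{Sim}. If $d\ge2$ and $V$ is smooth, the spectrum contains a half-line. This is the Bethe--Sommerfeld conjecture, proved in general by Parnovski \cite{Par} after work of Skriganov, Veliev, and others.

For almost periodic $V$, much less is known. In one dimension, Cantor spectrum occurs in many settings and is often generic in the sense of Baire \cite{ABD,AS,DFL,Eli,Mos}, although there are discrete models whose spectrum is an interval \cite{GSV,Poe}. In dimension $d\ge2$, a half-line has been found for rapidly approximated limit-periodic potentials in the plane \cite{KL} and for quasi-periodic trigonometric polynomials with generic frequencies \cite{KPS,KS}. In the other direction, there are limit-periodic potentials in every dimension whose whole spectrum is a Cantor set \cite{DFG19}. See \cite{HLQZ,KaPS} for Cantor spectrum in multidimensional discrete quasi-periodic models.

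Damanik, Fillman, and Gorodetski \cite{DFG21} formulated the expected picture for $d\ge2$: a ``typical'' almost periodic operator should have a half-line in its spectrum, and plausibly a Cantor structure at lower energies. They exhibited this coexistence for a separable potential built from the Fibonacci sequence. They also asked whether it occurs for almost periodic potentials, and what the type of the density of states measure is in that class \cite[Questions 4 and 5]{DFG21}.

The purpose of this paper is to decide both halves of the expected picture when ``typical'' is understood in the sense of measure. We use the standard substitute for Lebesgue almost every in infinite dimensions, due to Christensen \cite{Chr} and Hunt, Sauer, and Yorke \cite{HSY}.

\begin{definition}
Let $X$ be a Banach or Fr\'echet space. A Borel set $\mathcal G\subseteq X$ is \emph{prevalent} if there is a compactly supported Borel probability measure $\mathbb P$ on $X$ with $\mathbb P\{W: f+W\in\mathcal G\}=1$ for every $f\in X$. A property holds for \emph{almost every} element of $X$ if it holds on a prevalent set.
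\end{definition}

Prevalent sets are dense, countable intersections of them are prevalent, and in finite dimensions they are the Borel sets of full Lebesgue measure.

Let $\AP(\R^d)$ be the space of real-valued Bohr almost periodic functions with the supremum norm. Each $V\in\AP(\R^d)$ has a density of states measure $\nu_V$, whose support is $\sigma(H_V)$. For $V=0$, its distribution function is $N_0(E)=c_dE_+^{d/2}$, where $(2\pi)^dc_d$ is the volume of the unit ball. We write $\rho_0=N_0'$.

\begin{theorem}\label{t.main}
Let $d\ge2$. For almost every $V\in\AP(\R^d)$, the following hold.
\begin{itemize}
\item[(a)] The density of states measure has a density $\rho\in C^\infty(\R)$. In particular, the spectrum is the closure of its interior, so it has no Cantor part.
\item[(b)] We have $\rho(E)/\rho_0(E)\to1$ as $E\to\infty$. In particular, the spectrum contains a half-line.
\end{itemize}
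\end{theorem}

The result persists if we prescribe the hull, and almost periodicity is not needed. By a \emph{system} $(\Omega,T,\mu)$ we mean a continuous action $T$ of $\R^d$ on a compact metric space $\Omega$, with an ergodic Borel probability measure $\mu$. We call it \emph{non-periodic} if every orbit has measure zero. Examples are the hull of any almost periodic function that is not periodic, and the hull of the Penrose tilings. A real-valued $f\in C(\Omega)$ defines the potentials $V_\omega(x)=f(T^x\omega)$, with density of states measure $\nu_f$. The set $\Sigma_f=\supp\nu_f$ is the spectrum of $H_{V_\omega}$ for $\mu$-almost every $\omega$, and for every $\omega$ if $T$ is minimal. Let $C^r_T(\Omega)$ be the space of real-valued functions whose derivatives along $T$ up to order $r$ exist and are continuous on $\Omega$.

\begin{theorem}\label{t.hull}
Let $d\ge1$ and $r\in\{0,1,\dots,\infty\}$, and let $(\Omega,T,\mu)$ be any non-periodic system. Then {\rm(a)} holds for almost every $f\in C^r_T(\Omega)$. If $d\ge2$ or $r\ge1$, so does {\rm(b)}.
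\end{theorem}

For quasi-periodic potentials, we can also impose smoothness in all directions of the torus. Let $D>d$, and let $A$ be a real $D\times d$ matrix such that $A\R^d$ is dense in $\T^D$. Consider the potentials $V_\omega(x)=f(\omega+Ax)$.

\begin{theorem}\label{t.qp}
Let $s>0$ and $\gamma=\frac{D-d}{s}-d$. For every such $A$ and almost every $f\in C^s(\T^D)$, the following hold.
\begin{itemize}
\item[(i)] If $\gamma>1$, then $\nu_f$ is absolutely continuous.
\item[(ii)] If $\gamma>2m+2$ for an integer $m\ge0$, then $\nu_f$ has a $C^m$ density, and $\Sigma_f$ is the closure of its interior.
\item[(iii)] If $\gamma>7d+30$, and $d\ge2$ or $s\ge1$, then {\rm(b)} holds. In particular, $\Sigma_f$ contains a half-line.
\end{itemize}
\end{theorem}

Finally, the same behavior occurs in explicit examples.

\begin{theorem}\label{t.ex}
Let $V_0\in\AP(\R^d)$, and assume that $V_0$ is Lipschitz if $d=1$. Let $q_n\in\R^d$ satisfy $|q_n|\le2^{-n}$, and suppose that no nontrivial finite integer combination of the $q_n$ lies in the frequency module of $V_0$. Then {\rm(a)} and {\rm(b)} hold for
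\[
V(x)=V_0(x)+\lambda\sum_{n\ge1}n^{-2}\cos(q_n\cdot x)
\]
for every real $\lambda\ne0$.
\end{theorem}

\begin{remark}
(a) No separability of the potential is assumed in any of these theorems. By Theorem~\ref{t.main}, the almost periodic potentials with the coexistence property of \cite{DFG21} lie in the complement of a prevalent set.
\\[2mm]
(b) Theorem~\ref{t.hull} appears to be new already for $d=1$. There, a generic limit-periodic potential has Cantor spectrum of zero Lebesgue measure \cite{DFL}, so category and measure give opposite answers. For general ergodic potentials, the available regularity of the integrated density of states is log-H\"older continuity for $d\le3$ \cite{BK}.
\\[2mm]
(c) The condition $d\ge2$ cannot be dropped from part (b) of Theorem~\ref{t.main}; see Proposition~\ref{p.1d}.
\\[2mm]
(d) Theorem~\ref{t.qp} gives the Bethe--Sommerfeld property for all frequencies and almost all sampling functions, whereas \cite{KPS} treats trigonometric polynomials with generic frequencies. It covers H\"older classes for every $D>d$, and any prescribed finite smoothness once $D$ is large. It does not cover $C^\infty$ or analytic functions on a fixed torus.
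\end{remark}

Let us describe the strategy. We study the Laplace transform
\[
Z(z)=\int e^{-z\lambda}\,d\nu(\lambda),\qquad z=k^{-2}-it,
\]
of the density of states measure. It is the average over the hull of the heat kernel at the origin, and that kernel only feels the potential within a distance of about $k|t|$. If a perturbation equals a constant $c$ on such a region, it multiplies the kernel by $e^{-zc}$. We perturb by small, independent random constants on very large regions, at every scale. The resulting phases make $Z$ decay rapidly in $t$, whatever the unperturbed potential is. This gives smoothness. For large $k$, however, it says nothing about moderate $t$. That range is handled by a deterministic sum rule, and this is where $d\ge2$ enters.

Several of the ideas have precedents. The second moment argument is the operator analog of Berman's approach to local times \cite{Ber}, used for prevalent functions in \cite{GG}. Multiscale random series on a hull were used to prove localization by Chulaevsky \cite{Chu1} and by Damanik and Gorodetski \cite{DG}. Chulaevsky \cite{Chu2} also used piecewise constant long-range potentials to obtain smoothness of the density of states in random models. The sum rule is the one from Kohn's theory of insulators \cite{Koh}.

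Section~\ref{s.abs} contains the abstract Bethe--Sommerfeld criterion. In Section~\ref{s.back}, we prove a locality estimate for heat kernels, state three decay estimates for $Z$, and deduce the theorems from them. The decay estimates are proved in Sections~\ref{s.gen} and~\ref{s.qp}. Section~\ref{s.q} discusses the one-dimensional case and some open questions.

\section{An Abstract Bethe--Sommerfeld Criterion}\label{s.abs}

In this section, $\nu=\nu_f$ for an arbitrary system and some $f\in C(\Omega)$ with $\|f\|_\infty\le M$. We refer to \cite{CL,PF} for the standard facts about $\nu$. Comparison with the free operator gives
\begin{equation}\label{e.weyl}
N_0(\lambda-M)\le\nu((-\infty,\lambda])\le N_0(\lambda+M).
\end{equation}
Hence, for large $E=k^2$,
\begin{equation}\label{e.count}
\nu([E-y,E+y])\le Cyk^{d-2}\qquad(1\le y\le 2k^2).
\end{equation}
We first show that the Weyl law holds on intervals much shorter than $M$. We write $\varphi_\delta(\lambda)=\delta^{-1}\varphi(\lambda/\delta)$.

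\begin{lemma}\label{l.sum}
Assume that $d\ge2$ or that the $V_\omega$ are uniformly Lipschitz. Let $\varphi\in C_c^\infty(-1,1)$ be real-valued with $\int\varphi=1$. Then, with $E=k^2$ and $\delta=k^{-3/20}$,
\[
\int\varphi_\delta(E-\lambda)\,d\nu(\lambda)=\rho_0(E)\bigl(1+O(k^{-1/20})\bigr)\qquad\text{as }k\to\infty.
\]
\end{lemma}

\begin{proof}
For a typical $\omega$, restrict $V_\omega$ to a cube of side $L$ and extend it periodically. In the Lipschitz case, first cut it off within distance one of the boundary. The density of states measures of these potentials converge vaguely to $\nu$ as $L\to\infty$. It therefore suffices to treat an $L\Z^d$-periodic $V$, with constants that do not depend on $L$.

Consider the Floquet fibers $H=p^2+V$ in $L^2(\R^d/L\Z^d)$, where $p=-i\nabla+a$. Let $\lambda_n$ be their eigenvalues, $u_n$ orthonormal eigenfunctions, and $p_{nm}=\langle u_n,pu_m\rangle\in\mathbb C^d$. Let $\langle\,\cdot\,\rangle$ denote $L^{-d}$ times the average over $a\in[0,2\pi/L)^d$, so that $\int F\,d\nu=\langle\Tr F(H)\rangle$.
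\medskip

\noindent\textbf{The sum rule.} Define $g$ by $g'(\lambda)=-\varphi_\delta(E-\lambda)$ and $g(\infty)=0$. Thus $g=1$ below $E-\delta$ and $g=0$ above $E+\delta$. Let $g[\lambda,\lambda']$ be its divided difference. The function $a\mapsto\Tr(p_jg(H))$ is smooth and periodic, so its derivative in $a_j$ has mean zero. We have $\partial_{a_j}p_j=1$ and $\partial_{a_j}H=2p_j$. First order perturbation theory and summation over $j$ give
\begin{equation}\label{e.sumrule}
d\int g\,d\nu+2\Bigl\langle\sum_{n,m}g[\lambda_n,\lambda_m]\,|p_{nm}|^2\Bigr\rangle=0.
\end{equation}
Write $g[\lambda,\lambda']=\frac12(g'(\lambda)+g'(\lambda'))+e(\lambda,\lambda')$. If $g'(\lambda_n)\neq0$, then $\sum_m|p_{nm}|^2=\|pu_n\|^2=E+O(1)$. By \eqref{e.weyl} and \eqref{e.count}, the identity \eqref{e.sumrule} becomes
\[
2E\int\varphi_\delta(E-\lambda)\,d\nu=dN_0(E)+O(\delta^{-1}k^{d-2})+2R,\quad
R=\Bigl\langle\sum_{n,m}e(\lambda_n,\lambda_m)|p_{nm}|^2\Bigr\rangle.
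\]
Since $dN_0(E)=2E\rho_0(E)$, it remains to show that $R=O(k^{d-1/20})$.

Let $B=Vp-pV$, understood as a form. Then
\[
(\lambda_n-\lambda_m)p_{nm}=B_{nm}=\langle Vu_n,pu_m\rangle-\langle pu_n,Vu_m\rangle.
\]
For $\lambda_n\le E+\delta$, we have $\|pu_n\|\le Ck$. Moreover, $\|p(k^2+|H|)^{-1/2}\|\le C$. Hence
\begin{equation}\label{e.B}
\sum_m\frac{|B_{nm}|^2}{k^2+|\lambda_m|}\le C\qquad(\lambda_n\le E+\delta).
\end{equation}
Put $Y=k^{1/6}$ and $J=[E-Y,E+Y]$. Call a pair $(n,m)$ \emph{near} if $\lambda_n,\lambda_m\in J$, and \emph{far} otherwise.
\medskip

\noindent\textbf{Far pairs.} By symmetry, let $\lambda_n\le\lambda_m$. If $e(\lambda_n,\lambda_m)\ne0$, then $\lambda_n\le E+\delta$ and $\lambda_m\ge E-\delta$. For a far pair, this gives
\[
\lambda_m-\lambda_n\ge\tfrac12\max(Y,|\lambda_n-E|,|\lambda_m-E|).
\]
We use the bound
\[
|e(\lambda_n,\lambda_m)|\le\frac{C}{\lambda_m-\lambda_n}+|g'(\lambda_n)|+|g'(\lambda_m)|.
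\]
By \eqref{e.B} and \eqref{e.count}, the first term contributes to $|R|$ at most
\[
C\int_{\lambda\le E+\delta}\frac{k^2\,d\nu(\lambda)}{\max(Y,|\lambda-E|)^3}\le Ck^dY^{-2}.
\]
In the other two terms, one eigenvalue is within $\delta$ of $E$ and the other lies outside $J$. By \eqref{e.B}, the sum of $|p_{nm}|^2$ over the second index is at most $Ck^2Y^{-2}$. These terms therefore contribute at most $C\delta^{-1}k^dY^{-2}$.
\medskip

\noindent\textbf{Near pairs.} The error bound for the trapezoid rule gives $|e(\lambda,\lambda')|\le C\delta^{-3}|\lambda-\lambda'|^2$. So the near pairs contribute at most $C\delta^{-3}\|PBP\|_2^2$, where $P=\chi_J(H)$ and $\|X\|_2^2=\langle\Tr X^*X\rangle$.

Let $S=\{\xi\in\R^d:|\xi^2-E|\le Y^2\}$, $\Pi=\chi_S(p)$, and $G=(1-\Pi)P$. We have
\[
(p^2-E)G=G(H-E)P-(1-\Pi)VP.
\]
Thus $Y^2\|G\|\le\|(p^2-E)G\|\le Y\|G\|+M$, and so $\|(p^2-E)G\|\le2M$ for large $k$. It follows that $\|G\|\le CY^{-2}$ and $\|pG\|\le CkY^{-2}$. Therefore $PBP-P\Pi B\Pi P$ has operator norm at most $CkY^{-2}$. Since $\langle\Tr P\rangle\le CYk^{d-2}$, we obtain
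\[
\|PBP\|_2^2\le2\|\Pi B\Pi\|_2^2+Ck^dY^{-3}.
\]
In terms of the Fourier coefficients of $V$, which obey $\sum_q|\hat V(q)|^2\le M^2$,
\[
\|\Pi B\Pi\|_2^2=(2\pi)^{-d}\sum_q|\hat V(q)|^2\,|q|^2\,|S\cap(S-q)|.
\]
If $q\neq0$ and $\xi,\xi+q\in S$, then $|q|\le3k$ and $|2\xi\cdot q+q^2|\le2Y^2$. So $\xi$ lies in a slab of width $w=2Y^2/|q|$. For $d\ge2$, a slab of width $w$ contains a proportion at most $C(w/k)^{1/2}$ of any sphere whose radius is comparable to $k$. Hence
\[
|q|^2\,|S\cap(S-q)|\le C|q|^2\cdot Y^2k^{d-2}\cdot Y(k|q|)^{-1/2}\le CY^3k^{d-1},
\]
and $\|\Pi B\Pi\|_2^2\le CY^3k^{d-1}$. If instead $V$ is Lipschitz, then $B=i\nabla V$ is bounded, and the same estimate follows from $\langle\Tr\Pi\rangle\le CY^2k^{d-2}$.

Altogether,
\[
|R|\le C\delta^{-1}k^dY^{-2}+C\delta^{-3}\bigl(k^dY^{-3}+Y^3k^{d-1}\bigr)\le Ck^{d-1/20}.\qedhere
\]
\end{proof}

For $\operatorname{Re}z>0$, put $Z_f(z)=\int e^{-z\lambda}\,d\nu_f(\lambda)$. The function $t\mapsto Z_f(\beta-it)$ is the Fourier transform of the finite measure $e^{-\beta\lambda}d\nu_f(\lambda)$. By \eqref{e.weyl}, it is bounded by $C\beta^{-d/2}$ for $0<\beta\le1$.

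\begin{lemma}[Abstract Bethe--Sommerfeld Criterion]\label{l.abs}
Assume that $d\ge2$ or that the $V_\omega$ are uniformly Lipschitz. Suppose that
\begin{equation}\label{e.crit}
X_k:=\int_{|t|\ge k^{1/7}}|Z_f(k^{-2}-it)|\,dt=o(k^{d-2})\qquad\text{as }k=2^n\to\infty.
\end{equation}
Then $\nu_f$ has a continuous density $\rho$, and $\rho(E)/\rho_0(E)\to1$ as $E\to\infty$. In particular, $\Sigma_f$ contains a half-line.
\end{lemma}

\begin{proof}
Let $k=2^n$ be large and $\beta=k^{-2}$. Since $Z_f(\beta-it)$ is integrable in $t$, there is a continuous density $\rho$. Put $\rho_\beta(\lambda)=e^{-\beta\lambda}\rho(\lambda)$.

Choose $\varphi$ as in Lemma~\ref{l.sum} with vanishing moments of orders $1,\dots,499$, so that $|1-\hat\varphi(u)|\le C\min(1,|u|^{500})$. Let $E\in[k^2,4k^2]$ and $\delta=E^{-3/40}$. Then $\delta k^{1/7}\le k^{-1/140}$. Fourier inversion gives
\begin{align*}
|\rho_\beta(E)-(\rho_\beta*\varphi_\delta)(E)|&\le\frac1{2\pi}\int|Z_f(\beta-it)|\,|1-\hat\varphi(\delta t)|\,dt\\
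&\le CX_k+Ck^{d+1/7-500/140}=o(k^{d-2}).
\end{align*}
On the support of $\varphi_\delta(E-\cdot)$, we have $e^{-\beta\lambda}=e^{-\beta E}(1+O(\beta\delta))$. By Lemma~\ref{l.sum} and \eqref{e.count},
\[
(\rho_\beta*\varphi_\delta)(E)=e^{-\beta E}\rho_0(E)(1+o(1)).
\]
These estimates are uniform in $E\in[k^2,4k^2]$, and $e^{-\beta E}\ge e^{-4}$. The lemma follows.
\end{proof}

\section{Background}\label{s.back}

\subsection{Heat Kernels at Complex Times}

For bounded real $V$ and $\operatorname{Re}z>0$, let $K_V(z)=e^{-zH_V}(0,0)$ be the value of the continuous integral kernel at the origin. Then $K_{V+c}(z)=e^{-zc}K_V(z)$ for every constant $c$. We will use the standard formula
\begin{equation}\label{e.ZK}
Z_f(z)=\int_\Omega K_{V_\omega}(z)\,d\mu(\omega);
\end{equation}
see \cite{CL,PF} for real $z$, from which the general case follows by analyticity. Write $Q_\ell=[-\ell,\ell]^d$. The passage from real to complex times in the next proof follows Davies \cite[Section 3.4]{Dav}.

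\begin{lemma}\label{l.local}
Let $V,\widetilde V$ be real-valued and bounded by $M$, and let $z=\beta-it$ with $0<\beta\le1$. Then $|K_V(z)|\le C\beta^{-d/2}$. If $|V-\widetilde V|\le b$ on $Q_\ell$, then
\[
|K_V(z)-K_{\widetilde V}(z)|\le C\beta^{-d/2}\bigl(b|z|+e^{-c\ell^2\beta/|z|^2}\bigr).
\]
Here $C$ and $c>0$ depend only on $d$ and $M$.
\end{lemma}

\begin{proof}
Adding $M$ to both potentials, we may assume that they are nonnegative. With $\kappa=e^{-\beta H_V/4}(\cdot,0)$, we have
\begin{equation}\label{e.split}
K_V(z)=\int\kappa\cdot e^{-(z-\beta/2)H_V}\kappa\,dx.
\end{equation}
By the Feynman--Kac formula, $\kappa$ is dominated by the free heat kernel. Hence $|K_V(z)|\le C(\operatorname{Re}z)^{-d/2}$ on the whole right half-plane.

Suppose first that $b=0$, and put $F=K_V-K_{\widetilde V}$. For real $\tau$, only Brownian bridges that leave $Q_\ell$ contribute to $F(\tau)$. They have probability at most $2de^{-\ell^2/\tau}$. Thus $|F|\le C\beta^{-d/2}e^{-\ell^2/(2\beta)}$ on the segment $[\beta,2\beta]$, while $|F|\le C\beta^{-d/2}$ on the half-plane $\{\operatorname{Re}\zeta>\beta/2\}$. The harmonic measure of the segment in this half-plane, seen from $z$, is at least $c\beta^2/|z|^2$. This follows by scaling and comparison with the Green function with pole at $3\beta/2$. The two-constants theorem now gives the claim.

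In general, let $w=(\widetilde V-V)\chi_{Q_\ell}$. The previous step compares $\widetilde V$ with $V+w$. To compare $V+w$ with $V$, we may assume $0<b|z|<1$. Formula \eqref{e.split} defines $K_{V+\zeta w}(z)$ as an entire function of $\zeta$. For $|\zeta|\le1/(b|z|)$, we have $\|\zeta w\|_\infty\le1/|z|$. Then the operator in \eqref{e.split} has norm at most $e$, and $|\kappa|$ is at most $e$ times the free heat kernel. So $|K_{V+\zeta w}(z)|\le C\beta^{-d/2}$ on this disk. The Schwarz lemma yields $|K_{V+w}(z)-K_V(z)|\le Cb|z|\beta^{-d/2}$.
\end{proof}

Letting $\ell\to\infty$, we see that $Z_f(z)$ is continuous in $f$ with respect to the supremum norm.

\subsection{Decay Estimates and Proofs of the Theorems}

Let us state the three estimates that we will feed into the criterion. They concern the range
\begin{equation}\label{e.range}
z=k^{-2}-it,\qquad|t|\ge2,\qquad1\le k\le|t|^7.
\end{equation}
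The constants in them do not depend on $k$ or $t$.

\begin{prop}\label{p.gen}
Let $(\Omega,T,\mu)$ be a non-periodic system. There is a random function $W$, whose law has compact support in $C_T^\infty(\Omega)$, such that for every $f\in C(\Omega)$ and every $N$,
\[
\E|Z_{f+W}(z)|^2\le C_{f,N}\,k^{2d}|t|^{-N}
\]
in the range \eqref{e.range}. The same is true for every $f\in C(\Omega')$, if $\Omega'$ is a system with a continuous measure preserving factor map onto $\Omega$ and $W$ is pulled back to $\Omega'$.
\end{prop}

\begin{prop}\label{p.qp}
In the setting of Theorem~\ref{t.qp}, there is a random function $W$, whose law has compact support in $C^s(\T^D)$, such that for every $f\in C(\T^D)$ and every $\gamma'<\gamma$,
\[
\E|Z_{f+W}(z)|^2\le C_{f,\gamma'}\,k^{3d}|t|^{-\gamma'}
\]
in the range \eqref{e.range}.
\end{prop}

\begin{prop}\label{p.ex}
For the potential in Theorem~\ref{t.ex} and every $N$, we have $|Z(z)|\le C_Nk^d|t|^{-N}$ in the range \eqref{e.range}.
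\end{prop}

\begin{proof}[Proof of Theorems~\ref{t.main}--\ref{t.ex}]
Suppose that $\E|Z_{f+W}(z)|^2\le Ck^{3d}|t|^{-\gamma'}$ in the range \eqref{e.range}. We draw three conclusions.

If $\gamma'>1$, then $\int|Z_{f+W}(1-it)|^2\,dt<\infty$ almost surely. So $\nu_{f+W}$ is absolutely continuous.

If $\gamma'>2m+2$, then $\int|t|^m|Z_{f+W}(1-it)|\,dt<\infty$ almost surely, by the Cauchy--Schwarz inequality and Tonelli's theorem. So $\nu_{f+W}$ has a $C^m$ density $\rho$. Its support is the closure of the open set $\{\rho>0\}$, and is therefore the closure of its own interior.

If $\gamma'>7d+30$, then for $k\ge2^7$,
\[
\E X_k\le Ck^{3d/2}\,k^{(1-\gamma'/2)/7}=Ck^{d-2-\epsilon}
\]
with some $\epsilon>0$. Thus the sum of $k^{2-d}X_k$ over these $k=2^n$ is finite almost surely, and \eqref{e.crit} holds almost surely. Lemma~\ref{l.abs} then gives (b), provided $d\ge2$ or the potentials are Lipschitz.

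Each of these integral conditions defines a Borel set of sampling functions, because $Z_f(z)$ is jointly continuous in $f$ and $z$. Theorems~\ref{t.hull}, \ref{t.qp}, and~\ref{t.ex} now follow from Propositions~\ref{p.gen}, \ref{p.qp}, and~\ref{p.ex}, respectively. In the last case there is no randomness.

For Theorem~\ref{t.main}, fix a minimal translation action of $\R^d$ on $\Omega=\T^{d+1}$, and let $W$ be given by Proposition~\ref{p.gen}. Then $x\mapsto W(T^x0)$ is a random element of $\AP(\R^d)$ with compactly supported law. Given $V\in\AP(\R^d)$, let $\Omega'$ be the orbit closure of $(V,0)$ in the product of the hull of $V$ with $\Omega$. It is a compact group, and its Haar measure projects to that of $\Omega$. Now apply the last statement of Proposition~\ref{p.gen}.
\end{proof}

\section{General Non-Periodic Systems}\label{s.gen}

Our goal in this section is to prove Proposition~\ref{p.gen}. The random function will be assembled from functions that are constant on long pieces of orbits.

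\subsection{The Second Moment Estimate}

\begin{definition}
A finite family of continuous functions $h_i:\Omega\to[0,1]$ is \emph{$(\ell,\eta)$-separating} if for all pairs $(\omega,\omega')$ outside a set of $\mu\times\mu$ measure at most $\eta$, there is an $i$ with
\[
h_i=1\text{ on }T^{Q_\ell}\omega\qquad\text{and}\qquad h_i=0\text{ on }T^{Q_\ell}\omega'.
\]
\end{definition}

This property is preserved by pullback under measure preserving factor maps. From now on, the letter $\xi$, with any subscripts, denotes independent random variables with a fixed $C^\infty$ density supported in $[-1,1]$.

\begin{lemma}\label{l.second}
Let $W=\sum_\alpha\varepsilon_\alpha\xi_\alpha h_\alpha$, where $h_\alpha:\Omega\to[0,1]$ is continuous, $0<\varepsilon_\alpha\le1$, and $\sum_\alpha\varepsilon_\alpha h_\alpha$ converges uniformly. Suppose that some of the $h_\alpha$, all with the same coefficient $\varepsilon_\alpha=\varepsilon$, form an $(\ell,\eta)$-separating family. Then for $f\in C(\Omega)$, $z=\beta-it$ with $0<\beta\le1$, and every $m$,
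\[
\E|Z_{f+W}(z)|^2\le C\beta^{-d}\Bigl(\eta+(\varepsilon|t|)^{-m}+e^{-c\ell^2\beta/|z|^2}\Bigr).
\]
The constants depend only on $d$, $m$, $\|f\|_\infty$, and $\|\sum_\alpha\varepsilon_\alpha h_\alpha\|_\infty$.
\end{lemma}

\begin{proof}
Let $K(\omega)$ be the value of $K_V(z)$ for the potential $V(x)=(f+W)(T^x\omega)$. By \eqref{e.ZK},
\[
\E|Z_{f+W}(z)|^2=\iint\E\bigl[K(\omega)\overline{K(\omega')}\bigr]\,d\mu(\omega)\,d\mu(\omega').
\]
By Lemma~\ref{l.local}, the pairs that are not separated contribute at most $C\beta^{-d}\eta$.

Suppose that $h_\alpha$ separates $(\omega,\omega')$. Let $K^\circ$ be defined like $K$, with $\xi_\alpha$ replaced by zero. This replacement changes the potential on $Q_\ell$ by the constant $\varepsilon\xi_\alpha$ for $\omega$, and not at all for $\omega'$. By Lemma~\ref{l.local} with $b=0$, we have
\[
K(\omega)=e^{-z\varepsilon\xi_\alpha}K^\circ(\omega),\qquad K(\omega')=K^\circ(\omega')
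\]
up to errors of size $C\beta^{-d/2}e^{-c\ell^2\beta/|z|^2}$. Since $K^\circ$ is independent of $\xi_\alpha$,
\[
\bigl|\E\bigl[K(\omega)\overline{K(\omega')}\bigr]\bigr|\le C\beta^{-d}\Bigl(|\E e^{-z\varepsilon\xi_\alpha}|+e^{-c\ell^2\beta/|z|^2}\Bigr).
\]
Finally, $\beta\varepsilon\le1$, so integration by parts gives $|\E e^{-z\varepsilon\xi_\alpha}|\le C_m(\varepsilon|t|)^{-m}$.
\end{proof}

\subsection{Construction of Separating Families}

The next statement is a form of the Rokhlin lemma that does not require the action to be free. We prove it by correlated sampling, a device used in \cite{KT}.

\begin{lemma}\label{l.rokhlin}
In a non-periodic system, for all $\ell,\eta>0$, there is an $(\ell,\eta)$-separating family with $\sum_ih_i\le1$.
\end{lemma}

\begin{proof}
Choose $L>\ell$ with $\bigl(\frac{L-\ell}{L+\ell}\bigr)^d>1-\frac\eta3$. Orbits have measure zero, so the compact sets $T^{Q_{L+\ell}}\omega$ and $T^{Q_{L+\ell}}\omega'$ are disjoint for almost every pair $(\omega,\omega')$. Choose a finite Borel partition $U_1,\dots,U_J$ of $\Omega$ so fine that the pairs for which these two sets meet a common $U_j$ have measure at most $\eta/3$.

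For $R\le L+\ell$, set
\[
p_R(\omega,j)=\frac{|\{x\in Q_R:T^x\omega\in U_j\}|}{|Q_{L+\ell}|}.
\]
Then $\sum_jp_R(\omega,j)=(R/(L+\ell))^d$, and
\begin{equation}\label{e.sand}
p_{L-\ell}(\omega,j)\le p_L(T^x\omega,j)\le p_{L+\ell}(\omega,j)\qquad(x\in Q_\ell).
\end{equation}
Let $(j_n,v_n)$, $n\ge1$, be independent and uniformly distributed in $\{1,\dots,J\}\times[0,1]$. Let $n_R(\omega)$ be the first $n$ with $v_n<p_R(\omega,j_n)$, and consider the Borel sets
\[
G_n=\{\omega:n_{L-\ell}(\omega)=n_{L+\ell}(\omega)=n\}.
\]
Each $\omega$ belongs to $\bigcup_nG_n$ with probability $\bigl(\frac{L-\ell}{L+\ell}\bigr)^d$. We may therefore fix a realization with $\mu(\bigcup_nG_n)>1-\eta/3$.

By \eqref{e.sand}, $n_L=n$ on $T^{Q_\ell}G_n$, so these sets are pairwise disjoint. If $\omega,\omega'\in G_n$, then both $T^{Q_{L+\ell}}\omega$ and $T^{Q_{L+\ell}}\omega'$ meet $U_{j_n}$. Hence $\sum_n\mu(G_n)^2\le\eta/3$.

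Choose finitely many compact sets $F_n\subseteq G_n$ of total measure greater than $1-\eta/3$. The sets $T^{Q_\ell}F_n$ are compact and disjoint. So there are continuous functions $h_n:\Omega\to[0,1]$ with disjoint supports such that $h_n=1$ on $T^{Q_\ell}F_n$. For $n\ne n'$, the function $h_n$ separates every pair in $F_n\times F_{n'}$. The remaining pairs have measure at most $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.gen}]
For each $j\ge1$, take a $(2^j+1,2^{-j})$-separating family from Lemma~\ref{l.rokhlin}. Convolve its members along the orbits with a fixed smooth probability density supported in $Q_1$. This gives a $(2^j,2^{-j})$-separating family $\{h_{j,i}\}_i$. The sums $\sum_i\xi_{j,i}h_{j,i}$ are bounded in each $C^r_T(\Omega)$, uniformly in $j$ and in the coefficients. Set
\[
W=\sum_{j\ge1}j^{-2}\sum_i\xi_{j,i}h_{j,i}.
\]
This series defines a continuous map from a countable product of copies of $[-1,1]$ into $C^\infty_T(\Omega)$. So the law of $W$ has compact support.

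Given $N\ge1$ and $z$ as in \eqref{e.range}, let $j$ be the least integer with $2^j\ge|t|^{N+9}$. We apply Lemma~\ref{l.second} to the $j$-th family, with $\beta=k^{-2}$. We have
\[
\eta\le|t|^{-N},\qquad\varepsilon|t|\ge\frac{c_N|t|}{\log^2|t|},\qquad\frac{\ell^2\beta}{|z|^2}\ge\frac{t^2}2.
\]
Taking $m=N+1$ gives the estimate. The same argument applies on $\Omega'$.
\end{proof}

\section{Quasi-Periodic Potentials and Explicit Examples}\label{s.qp}

On a torus, we can build separating families with control of their derivatives. It does not matter if the pieces of orbit nearly intersect themselves, and for this reason no Diophantine condition appears.

\begin{lemma}\label{l.tube}
For $\ell\ge1$ and $0<r\le1/2$, there is an $(\ell,C\ell^dr^{D-d})$-separating family $\{h_i\}$ on $\T^D$ such that
\[
\Bigl\|\sum_ia_ih_i\Bigr\|_{C^s}\le Cr^{-s}\max_i|a_i|
\]
for all real $a_i$. The constant depends only on $A$ and $s$.
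\end{lemma}

\begin{proof}
The set $\mathcal U=AQ_\ell+[-r,r]^D$ is a symmetric convex body in $\R^D$ of volume at most $C\ell^dr^{D-d}$. Let $U_n$ be the projection of its dilate $n\mathcal U$ to $\T^D$. Since $6\mathcal U$ is covered by boundedly many translates of $\mathcal U$, we have $\mu(U_6)\le C\mu(U_1)$.

Choose a maximal family of points $\omega_i$ for which the sets $\omega_i+U_1$ are disjoint. Then the sets $\omega_i+U_2$ cover the torus. If $\omega\in\omega_i+U_4$, then $\omega_i+U_1\subseteq\omega+U_6$. So each point lies in at most $C$ of the sets $\omega_i+U_4$.

Let $\psi$ be a smooth probability density supported in $[-1,1]^D$. Let $h_i$ be the convolution of the indicator function of $\omega_i+U_4$ with $r^{-D}\psi(\cdot/r)$. The bound on the $C^s$ norm follows from the bounded overlap. Moreover, $h_i=1$ on $\omega_i+U_3$, and $h_i=0$ outside $\omega_i+U_5$.

Given $\omega$, choose $i$ with $\omega\in\omega_i+U_2$. Then $h_i=1$ on $T^{Q_\ell}\omega$. Also, $h_i=0$ on $T^{Q_\ell}\omega'$ unless $\omega'\in\omega_i+U_6\subseteq\omega+U_8$. Since $\mu(U_8)\le C\ell^dr^{D-d}$, the family is separating as claimed.
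\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.qp}]
For $n,j\ge1$, let $\{h_{n,j,i}\}_i$ be the family from Lemma~\ref{l.tube} with $\ell=2^n$ and $r=2^{-j}$. Set
\[
W=\sum_{n,j\ge1}\frac{2^{-js}}{n^2j^2}\sum_i\xi_{n,j,i}h_{n,j,i}.
\]
The series converges in $C^s(\T^D)$, uniformly in the coefficients. So the law of $W$ has compact support.

Fix a small $\epsilon>0$. Given $z$ as in \eqref{e.range}, choose $n$ and $j$ so that, up to constant factors,
\[
\ell\asymp k|t|^{1+\epsilon},\qquad r^s\asymp|t|^{\epsilon-1}.
\]
Then $n,j\le C\log|t|$. The parameters in Lemma~\ref{l.second} satisfy
\[
\varepsilon|t|\ge\frac{c|t|^\epsilon}{\log^4|t|},\qquad
\frac{\ell^2\beta}{|z|^2}\ge c|t|^{2\epsilon},\qquad
\eta\le Ck^d|t|^{d(1+\epsilon)-(1-\epsilon)(D-d)/s}.
\]
The last exponent of $|t|$ tends to $-\gamma$ as $\epsilon\to0$. Choosing $\epsilon$ small and then $m$ large proves the proposition.
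\end{proof}

In the explicit examples, the phases of the cosines take over the role of the random coefficients.

\begin{proof}[Proof of Proposition~\ref{p.ex}]
By the assumption on the $q_n$, the translation action on the product of the hull of $V_0$ with $\T^\infty$ is minimal. So in \eqref{e.ZK} we may integrate over the potentials
\[
\widetilde V(x)=\widetilde V_0(x)+\lambda\sum_nn^{-2}\cos(q_n\cdot x+\theta_n),
\]
where $\widetilde V_0$ in the hull of $V_0$ and the phases $\theta_n$ are independent and Haar distributed.

Given $N\ge1$ and $z$ as in \eqref{e.range}, let $\ell=|t|^9$, and let $j$ be the least integer with $2^j\ge|t|^{N+10}$. Let $w(x)$ be the part of the cosine series with $j\le n<j+4N$. Then $|w(x)-w(0)|\le C\ell2^{-j}$ on $Q_\ell$. By Lemma~\ref{l.local},
\[
K_{\widetilde V}(z)=e^{-zw(0)}K_{\widetilde V-w}(z)+O(k^d|t|^{-N}).
\]
The factor $K_{\widetilde V-w}(z)=O(k^d)$ does not depend on the $4N$ phases in $w$. By stationary phase, each of them contributes
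\[
\Bigl|\frac1{2\pi}\int_0^{2\pi}e^{-z\lambda n^{-2}\cos\theta}\,d\theta\Bigr|\le C_\lambda\,n|t|^{-1/2}.
\]
Since $n\le C_N\log|t|$, the product of these bounds is $O(|t|^{-N})$.
\end{proof}

\section{Discussion and Open Questions}\label{s.q}

We first show that, for continuous potentials, the half-line is a multidimensional phenomenon.

\begin{prop}\label{p.1d}
Let $d=1$, and let $X$ be $\AP(\R)$ or the space of real-valued continuous functions on the hull of a nonconstant almost periodic function. For every compact $\mathcal K\subseteq X$, there is $f\in X$ such that $\Sigma_{f+g}$ contains no half-line for any $g\in\mathcal K$. In particular, it is not true that the spectrum contains a half-line for almost every element of $X$.
\end{prop}

\begin{proof}
We identify elements of $X$ with almost periodic functions, and write $\bar g$ for the mean of $g$. Fix $a>0$. We claim that for all sufficiently large $k$ and all $g\in\mathcal K$, the potential $V=g+a\cos2kx$ has no spectrum within distance $a/4$ of $k^2+\bar g$.

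Write a solution at energy $k^2+e$, with $|e-\bar g|\le a/4$, in the form
\[
u=v_1e^{ikx}+v_2e^{-ikx},\qquad u'=ik(v_1e^{ikx}-v_2e^{-ikx}).
\]
In the variable $y=x/(2k)$, the vector $v=(v_1,v_2)$ satisfies
\[
\frac{dv}{dy}=-i(V-e)\begin{pmatrix}1&e^{-2ikx}\\-e^{2ikx}&-1\end{pmatrix}v.
\]
The coefficient matrix is bounded. As $k\to\infty$, its integral over any $y$-interval of length at most one differs by $o(1)$ from that of
\[
-i\begin{pmatrix}\bar g-e&a/2\\-a/2&e-\bar g\end{pmatrix}.
\]
This is uniform in the interval and in $g$, because $\mathcal K$ is equicontinuous and the means converge uniformly on $\mathcal K$. The limiting matrix has real eigenvalues $\pm(a^2/4-(\bar g-e)^2)^{1/2}$, which are bounded away from zero. So the propagators over unit $y$-intervals are uniformly close to a fixed hyperbolic matrix. By the cone criterion, the equation has an exponential dichotomy on $\R$, which proves the claim.

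Now let $f=\sum_{j\ge1}8^{-j}\cos2k_jx$, with $k_j\to\infty$ and with $2k_j$ in the frequency module if a hull is prescribed. Choose $k_j$ inductively, applying the claim with $a=8^{-j}$ to the translate of $\mathcal K$ by the first $j-1$ terms. The later terms have total norm at most $a/7<a/4$. Hence $k_j^2+\bar g\notin\Sigma_{f+g}$ for all $j$ and all $g\in\mathcal K$. For the last statement, take $\mathcal K$ to be the support of any candidate measure $\mathbb P$.
\end{proof}

Our method needs perturbations that vary slowly along the orbits and are not too small. The following questions are beyond its reach.

\begin{quest}
Let $d\ge2$ and fix $D$ and $A$. Does $\Sigma_f$ contain a half-line for almost every $f\in C^s(\T^D)$ when $s$ is large, or for almost every analytic $f$?
\end{quest}

The constant in Theorem~\ref{t.qp}(iii) has not been optimized. However, the estimate in Proposition~\ref{p.qp} gives no decay at all once $s\ge(D-d)/d$. In that range one must use dispersion, as in \cite{KPS}, and it remains possible that a Cantor part is typical there.

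\begin{quest}
Does the spectrum contain a half-line for potentials that are determined by the tiles of a Penrose tiling?
\end{quest}

Theorem~\ref{t.hull} gives a positive answer for almost every continuous function on the Penrose hull. Such functions depend, weakly, on arbitrarily distant tiles. Potentials of finite local complexity, including those of \cite{DFG21}, are not covered.

\begin{quest}
What is the type of the spectral measures of $H_V$ for almost every $V\in\AP(\R^d)$?
\end{quest}

We have determined only their average, the density of states measure. In one dimension, the constructions in \cite{DG} suggest pure point spectrum. In higher dimensions, we do not know whether a single type is prevalent at high energies.

\end{document}
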